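# Universal slope bounds for Bernoulli free boundaries, and an improvement of Amick's bound for water waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Varvaruca proved that the free boundary of a weak solution of a Bernoulli problem in a strip-like domain is a continuous graph when the Bernoulli function $h$ is decreasing and log-concave. We show that if a positive power of $h$ is concave, the graph is Lipschitz, with a constant depending only on that power. In particular, every steady irrotational gravity wave of finite depth has inclination less than $37.5^\circ$. No symmetry, periodicity, monotonicity or smoothness is assumed. For Stokes and solitary waves we prove the bound $30.7^\circ$, improving Amick's 1987 bound of $31.15^\circ$.

## 1. Known and new results

Let $h\in C((0,d])\cap C^{1,\alpha}_{\rm loc}((0,d))$ be strictly decreasing, with $h(d)=0$. The Bernoulli problem asks for a curve $\mathcal S$ above the bed $Y=0$ and a harmonic function $\psi$ between them, with $\psi=0$ on the bed and
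$$\psi=H,\qquad |\nabla\psi|=h(Y)\qquad\text{on }\mathcal S .$$
Gravity water waves correspond to $h(Y)=\sqrt{2g(d-Y)}$.

We use the weak solutions of [V1], in the equivalent conformal form established there. A *weak solution* is a holomorphic function $W=U+iV$ of $z=x+iy$ in $|y|<H$, continuous on the closure, such that:

- $W(\bar z)=\overline{W(z)}$, and $V$ is bounded;
- $W'$ and $1/W'$ belong to the Hardy space $\mathcal H^1$ of the strip;
- $u(x)+iv(x):=W(x+iH)$ is injective, $0<v\le d$, and $u(\pm\infty)=\pm\infty$;
- $h(v)|W'|=1$ almost everywhere on the *surface* $y=H$.

Then $(u,v)$ parametrizes $\mathcal S$. Write
$$f=1/W'=e^{\tau-i\theta},\qquad q=e^\tau,\qquad \theta_*=\sup|\theta|,$$
with $\theta=0$ on the bed. Thus $\theta$ is the inclination of the streamlines.

**Arbitrary solutions.** The main theorem of [V1] says that if $\log h$ is concave, then $u'>0$ almost everywhere, so $\mathcal S$ is a continuous graph. (The preprint misprints this as $v'>0$.) Periodic deep-water versions are in [Sp, V2]. For water waves, stagnation points are isolated $120^\circ$ corners [VW]; see also [DYZ]. These results give no uniform bound on the slope, and I know of no such bound for arbitrary waves.

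**Symmetric monotone waves.** Amick [A] proved $\theta_*<31.15^\circ$. I know of no later improvement, and this is still the bound quoted in [SW, W]. Bounds of $45^\circ$ were obtained by another method in [PT], and with favourable vorticity in [SW]. McLeod [M] showed that $\theta_*$ can exceed $30^\circ$. Numerically the supremum is about $30.38^\circ$ [LF, CG].

**Theorem A.** *Suppose that $h^{1/\beta}$ is concave for some $\beta>0$. Then every weak solution satisfies*
$$\Big(1+\frac1\beta\Big)e^{\theta_*^2/8}\sin\theta_*<1.923,\qquad \tan\theta_*\le 250(1+\beta).$$
*Hence $\mathcal S$ is a Lipschitz graph with a constant depending only on $\beta$. For gravity waves ($\beta=\frac12$) we have $\theta_*<37.5^\circ$. If $h$ is only assumed log-concave, there is no universal slope bound.*

By a *Stokes or solitary wave* we mean a non-flat irrotational gravity wave with an even profile, of one of two kinds:

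- periodic, on finite or infinite depth, and monotone from trough to crest;
- on finite depth, monotone increasing up to a single crest, and asymptotic to a uniform stream.

The crest may be smooth, or it may be a stagnation point. In the latter case $|\theta|\to30^\circ$ along the surface at the crest, by the Stokes conjecture [AFT, Pl, VW].

**Theorem B.** *Every Stokes or solitary wave satisfies $\theta_*<30.7^\circ$. At a smooth crest the downward acceleration of the fluid is at most $2g/5$.*

This removes more than half of the gap between Amick's bound and the numerical value. The computed limiting crest acceleration is $0.388g$ [LF]. The constants in Theorems A and B are not claimed to be sharp.

Theorem A follows from boundary integral identities at a point of almost maximal slope. Theorem B uses the maximum principle for functions of the complex velocity and acceleration, an idea due to Amick [A]. The new ingredients there are an omitted-value lemma and a nonlinear barrier. Auxiliary notation is local to Sections 2 and 3, and $K$ denotes positive constants that may change from line to line.

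## 2. Proof of Theorem A

### 2.1. Boundary identities

We use the following facts from [V1].

- The functions $u,v$ are locally absolutely continuous, with $u'+iv'=e^{i\theta}/h(v)$.
- The set $\{v=d\}$ is closed and null. Near every other surface point, called *regular*, $W$ is $C^{2,\alpha}$.
- The functions $\tau,\theta,W'$ are the Poisson integrals of their boundary values.

Since $\log h$ is concave, $u'>0$ almost everywhere. Therefore $\operatorname{Re}W'>0$ and $\theta_*\le\pi/2$. We may assume $\theta_*>0$. After a reflection, we may also assume that $\theta_*$ is the supremum of $\theta$ over regular surface points.

Put $N=1+1/\beta$ and $p=1-1/N=1/(1+\beta)$. On the surface define
$$r=\int_v^d h(Y)\,dY,\qquad L=-N\frac{h'(v)}{h(v)^2}.$$
Then $r$ is bounded, $r'=-\sin\theta$, and $N\tau_x=-L\sin\theta$.

Regard $q^N$ as a function of $r$. Its derivative is $-p^{-1}(h^{1/\beta})'(v)$, so it is concave, and it vanishes at $r=0$. Fix a regular point $x_0$, indicate values there by the subscript $0$, and put $R=(q/q_0)^N$. This concavity and that of $h^{1/\beta}$ give
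$$R\le1+L_0(r-r_0),\qquad R^p-1\le pL_0q_0(v_0-v).\tag{1}$$

Let $s_\lambda(t)=\lambda^{-1}\sinh\lambda t$, with $s_0(t)=t$, and let $\mathsf s=s_{\pi/(2H)}$. For a function $F$ on the surface put
$$\Delta F(x)=2F(x_0)-F(x_0+x)-F(x_0-x).$$
We differentiate the Poisson formula of the strip in $y$ at $x_0$. Since $\theta$ is odd in $y$ and $\tau$ is even, the Cauchy–Riemann equations give
$$\frac{L_0\sin\theta_0}{N}=\frac{\theta_0}{H}+\frac1\pi\int_0^\infty\frac{\Delta\theta}{\mathsf s^2}\,dx,\qquad
\theta_x(x_0)=\frac1\pi\int_0^\infty\Delta\tau\,\frac{\mathsf s'}{\mathsf s^2}\,dx.\tag{2}$$
The odd formula also applies to $V$. Using $v>0$ and $\int_0^\infty(\mathsf s'-1)\mathsf s^{-2}dx=\pi/(2H)$, we obtain
$$\frac{\cos\theta_0}{q_0}=\frac{v_0}{H}+\frac1\pi\int_0^\infty\frac{\Delta v}{\mathsf s^2}\,dx\ \ge\ \frac1\pi\int_0^\infty\Delta v\,\frac{\mathsf s'}{\mathsf s^2}\,dx.\tag{3}$$

### 2.2. A limiting profile

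Set $\Phi=Ne^{\theta_*^2/8}\sin\theta_*$. On $[0,\pi/2]$ we have $\cos t\le e^{-t^2/2}$ and $\sin t\le te^{-t^2/6}$. Hence $\Phi\le N\theta_*$, and for $|\theta|\le\theta_*$,
$$0\le\sin\theta_*-\sin\theta=2\cos\frac{\theta_*+\theta}2\sin\frac{\theta_*-\theta}2\le e^{-\theta_*^2/8}(\theta_*-\theta).\tag{4}$$
Let $j(R)=R^p-1-p\log R$. This function is nonnegative, and it decreases on $(0,1]$.

**Lemma 1.** *There exist $\lambda\ge0$ and a Lipschitz function $\rho:\mathbb R\to[0,\infty)$, with $\rho(0)=1$ and $\rho'\le1$, such that, for $s=s_\lambda(t)$,*
$$\lambda+I\le\frac\pi\Phi,\qquad\text{where }\ I=\int_0^\infty\frac{1-\rho'(-t)}{s^2}\,dt,\tag{5}$$
$$\int_0^\infty\log\big(\rho(t)\rho(-t)\big)\frac{ds}{s^2}\ge0,\tag{6}$$
$$\int_0^\infty j\big(\min\{1,\rho(-t)\}\big)\frac{ds}{s^2}\le\pi p\cot\theta_*.\tag{7}$$

*Proof.* The supremum $\theta_*$ need not be attained, so we use an Omori–Yau type penalization.

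For each integer $n\geq1$, choose a regular point where $\theta>\theta_*-1/n$. On its component of $\{r>0\}$ let $\xi=\int dx/r$, measured from that point. Since $r$ is bounded and Lipschitz, $\xi$ maps the component onto $\mathbb R$. Let $x_n$ maximize $\theta-\xi^2/n$, and indicate values there by the subscript $n$. Then
$$\theta_n>\theta_*-1/n,\qquad |\xi_n|\le1,\qquad r_n|\theta_x(x_n)|\le2/n .$$
For $|x|\le r_n/2$ we have $\xi(x_n+x)-\xi_n=x/r_n+O(x^2/r_n^2)$. Consequently, with $\Delta$ centred at $x_n$,
$$\theta_n-\theta(x_n+x)\ge-\frac Kn\min\Big\{\frac{|x|}{r_n},1\Big\},\qquad \Delta\theta(x)\ge-\frac Kn\min\Big\{\frac{x^2}{r_n^2},1\Big\}.\tag{8}$$

We next show that $L_nr_n$ stays away from zero. Put $M=2/\sin\theta_*$. Since $r(x_n+Mr_n)\ge0$,
$$\int_{x_n}^{x_n+Mr_n}(\theta_*-\theta)\,dx\ge\int_{x_n}^{x_n+Mr_n}(\sin\theta_*-\sin\theta)\,dx\ge r_n.$$
Also $\mathsf s\le Kr_n$ on $[0,Mr_n]$. The first identity in (2), together with (8), now gives $L_nr_n\ge K^{-1}-K/n$.

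Introduce $t=(x_n-x)L_n\sin\theta_n$ and define
$$\phi_n(t)=N(\theta_n-\theta),\qquad \rho_n(t)=1+L_n(r-r_n),\qquad R_n(t)=(q/q_n)^N.$$
Then $0\le R_n\le\rho_n$ and $\rho_n'=\sin\theta/\sin\theta_n$. The numbers $\lambda_n=\pi/(2HL_n\sin\theta_n)$ are bounded. With $s=s_{\lambda_n}(t)$, relations (1)–(3) give
$$2N\theta_n\lambda_n+\int_0^\infty\frac{\phi_n(t)+\phi_n(-t)}{s^2}\,dt=\pi,\tag{9}$$
$$\int_0^\infty\log\big(R_n(t)R_n(-t)\big)\frac{ds}{s^2}=o(1),\tag{10}$$
$$\int_0^\infty\big[j(R_n(t))+j(R_n(-t))\big]\frac{ds}{s^2}\le\pi p\cot\theta_n+o(1).\tag{11}$$
By (8),
$$\phi_n(t)\ge-o(1)\min\{|t|,1\},\qquad \phi_n(t)+\phi_n(-t)\ge-o(1)\min\{t^2,1\}.\tag{12}$$

Pass to a subsequence along which $\lambda_n\to\lambda$, $\rho_n\to\rho$ locally uniformly, and $\phi_n\to\phi$ weak-$*$ in $L^\infty$. By (4), $0\le\Phi(1-\rho')\le\phi$. Thus (9) and (12) imply (5).

They also imply $\int_{-t}^t|\phi_n|\le Kt^2$ for $t\le1$. Hence $\rho_n(t)+\rho_n(-t)-2\le Kt^2$ for $t\le 1$, and for all $t>0$,
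$$\log\big(\rho_n(t)\rho_n(-t)\big)\le K\min\{t^2,\log(2+t)\}.$$
Since $s'/s^2\le K/t^2$, the reverse Fatou lemma and (10) give (6). Finally, $j(R_n)\ge j(\min\{1,\rho_n\})$, so Fatou's lemma and (11) give (7). ∎

### 2.3. The two bounds

Let $\mu=0.2784\ldots$ be the solution of $1+\mu+\log\mu=0$. We claim that
$$\lambda+I\ge(1+\mu)^2.\tag{13}$$

Write $w(s)=\rho(-t)$. Since $\rho'\le1$ and $t\le s$, we have $w\ge1-s$ and $\rho(t)\le1+s$. Fubini's theorem and the identity $\int_0^\infty2(s-t)s^{-3}ds=\lambda$ give
$$\lambda+I=\int_0^\infty\frac{2(w-1+s)}{s^3}\,ds .$$
Put $w_*=\max\{1-s,\mu s\}$. Direct integration gives
$$\int_0^\infty\frac{2(w_*-1+s)}{s^3}ds=(1+\mu)^2,\qquad \int_0^\infty\frac{\log((1+s)w_*)}{s^2}ds=1+\mu+\log\mu=0 .$$
At each $s$, either $w_*=\mu s$ or $w\ge w_*\ge\mu s$. In both cases $w-w_*\ge\mu s\log(w/w_*)$. Therefore
$$\lambda+I-(1+\mu)^2\ge2\mu\int_0^\infty\frac{\log((1+s)w)}{s^2}\,ds\ge0$$
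by (6). This proves (13).

By (5) and (13), $\Phi\le\pi/(1+\mu)^2<1.923$. For $N=3$ and $\theta_*\ge37.5^\circ$ we would have $\Phi>1.926$. Hence $\theta_*<37.5^\circ$ for gravity waves.

This argument used only (2) and the first inequality in (1). These also hold for Stokes waves on infinite depth, with $H=\infty$ and $\mathsf s(x)=x$. So those waves also satisfy $\theta_*<37.5^\circ$.

For the second bound we may assume $\theta_*\ge\pi/3$. Then (5) gives $\lambda,I\le3.63$. For $0<t\le1/8$ it follows that $s\le1.04\,t$ and
$$\rho(-t)\le1-t+Is^2\le1-t/2 .$$
Thus $j(\rho(-t))\ge e^{-pt/2}-1+pt/2\ge p^2t^2/9$. Now (7) yields $\pi p\cot\theta_*\ge p^2/78$, so $\tan\theta_*\le250/p$.

### 2.4. Log-concavity alone gives no bound

We use Packham's explicit model solitary wave [Pa]. For $0<H<\pi/6$ let
$$W=z+\frac{\tan2H}{2i}\log\frac{\cosh(z+2iH)}{\cosh(z-2iH)},\qquad f=\frac1{W'}=1-\frac{\sin^22H}{\cosh^2z}.$$
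In the strip $|f-1|\le4\sin^2H<1$, so $W'$ and $1/W'$ are bounded and $\operatorname{Re}W'>1/2$. On the surface,
$$|f|=\frac{|\cosh(x+3iH)|}{|\cosh(x+iH)|}=e^{2(H-v)\cot2H}.$$
Thus $W$ is a weak solution for the decreasing log-concave function
$$h(Y)=e^{2(H-Y)\cot2H}\big(1-(Y-\max v)_+^2\big),\qquad d=1+\max v.$$
Fix $x>0$. As $H\to\pi/6$, we have $-\theta(x)\to\pi/2-3\arg\cosh(x+i\pi/6)$. Taking $x$ small shows that $\theta_*\to\pi/2$. This completes the proof of Theorem A. ∎

## 3. Proof of Theorem B

### 3.1. The function $A$

Let $Q$ be the half-cell in the $z$-plane between the crest line and the trough line to its left. For a solitary wave, $Q$ extends to $x=-\infty$. We have $\theta=0$ on the vertical sides of $Q$ and on the bed. Away from stagnation points the solution is smooth up to the surface, where
$$\theta_y=-\tau_x=gq^{-3}\sin\theta .$$
By Hopf's lemma, $\theta>0$ in $Q$ and on its open surface. By Section 2.3, $\theta_*<37.5^\circ$.

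Define the holomorphic function
$$A=\frac{(f^3)'}{3ig}.$$
It is real on the vertical sides of $Q$. It is imaginary on the bed, with $\operatorname{Im}A=q^3\theta_y/g\ge0$ on the bed of $Q$. It tends to $0$ at infinity in $Q$. On the surface,
$$A=e^{-3i\theta}B,\qquad B=k+i\sin\theta,\qquad k=-q^3\theta_x/g .$$
At a smooth crest, $gk$ is the downward acceleration.

At a stagnation crest, $A$ extends continuously with value $1/2$. To see this, put the origin at the crest. On the surface, $q^3=3g|\int_0^x\sin\theta|\sim\frac32g|x|$. The functions $f(\epsilon z)^3/(3g\epsilon)$ therefore have surface moduli tending to $|x|/2$, and their arguments tend to $\arg(iz)$. The boundary condition is scale invariant, so the usual bootstrap with Privalov's theorem bounds them in $C^{1,1/2}$ locally away from $0$, up to the surface. They converge there to $iz/2$ in $C^1$, which gives $A\to1/2$.

On the surface of $Q$ we use the notation
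$$S=\sin3\theta,\quad C=\cos3\theta,\quad a=\frac{\sin\theta}{\sin3\theta}=\frac1{1+2\cos2\theta},$$
$$\varepsilon=\tfrac12-a,\quad b=8a^3\cos\theta,\quad \kappa=k-aC .$$
The function $a$ increases with $\theta$, with $a(0)=1/3$ and $a(30^\circ)=1/2$. Elementary trigonometry gives
$$\cos^2\theta=\frac{1+a}{4a},\qquad aC=(1-2a)\cos\theta,\qquad S^2=\frac{3a-1}{4a^3},\tag{14}$$
$$A=a+\kappa e^{-3i\theta},\qquad 3k-\cos\theta=3\kappa-bS^2 .$$
Let a dot denote $(q^3/g)\partial_x$. On the surface $\dot\theta=-k$, and
$$\dot f/f=iB,\qquad \operatorname{Im}(e^{3i\theta}\dot A)=3k^2-k\cos\theta.\tag{15}$$

**Lemma 2.** *Let $a_*=\max\{1/2,a(\theta_*)\}$. On the closed flow domain, $A$ takes no real value greater than $a_*$.*

*Proof.* Suppose otherwise. By periodicity or decay, the largest real value is attained. It is not attained in the interior, by the open mapping theorem, nor on the bed. At a surface point with $\theta\ne0$, $A$ is real only when $A=a\le a_*$.

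So the value is attained at a smooth crest or trough, where $A=k>1/2$. On the vertical line below this point $A$ is real, and (15) gives $(q^3/g)A_y=k-3k^2<0$ at the surface. Hence $A$ is larger just below the surface, a contradiction. ∎

**Lemma 3.** *Let $c,\gamma\in\mathbb R$, and let $\Psi$ be holomorphic with $\Psi'\ne0$. Suppose that $\operatorname{Im}\Psi(c-A)-\gamma\theta$ has a local maximum, relative to the closed flow domain, at a regular surface point. Put $\omega=1/\Psi'(c-A)$ there. If $\operatorname{Im}(e^{3i\theta}\omega)\ge0$, then*
$$E:=k(3\kappa-bS^2)-\gamma\operatorname{Re}(Be^{3i\theta}\omega)\le0 .$$

*Proof.* The function is the imaginary part of $F=\Psi(c-A)+\gamma\log f$. At the maximum, $\dot F=\Lambda$ is real and nonnegative. By (15), $\dot A=(i\gamma B-\Lambda)\omega$. Multiplying by $e^{3i\theta}$ and taking imaginary parts gives $E=-\Lambda\operatorname{Im}(e^{3i\theta}\omega)$. ∎

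### 3.2. A linear barrier

**Lemma 4.** *On the surface, $P_1:=a+4\kappa\cos\theta\cos2\theta\le3/5$.*

*Proof.* Suppose that $\bar c=\sup P_1>3/5$. If $\theta_*>30^\circ$, then $k=0$ and $\kappa>0$ at a steepest point. So in all cases $\bar c>a_*$.

Take $c$ with $\max\{3/5,a_*\}<c<\bar c$. By Lemma 2, $\arg(c-A)-\theta$ is a bounded harmonic function in $Q$. It is nonpositive on the sides and on the bed, and has nonpositive upper limit at infinity and at a corner. At a surface point with $\theta>0$ it is positive exactly when $P_1>c$, because
$$\operatorname{Im}\big((c-A)e^{-i\theta}\big)=(P_1-c)\sin\theta .$$
It therefore attains a positive maximum at a regular surface point with $\theta>0$ and $c<P_1\le\bar c$.

At that point put $\delta=c-a>0$ and $\kappa_0=\delta/(4\cos\theta\cos2\theta)$. Then $0<\kappa-\kappa_0\le K(\bar c-c)$. Lemma 3 applies with $\Psi=\log$, $\gamma=1$ and $e^{3i\theta}\omega=\delta e^{3i\theta}-\kappa$. It gives
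$$E(\kappa)=(\kappa+aC)(4\kappa-bS^2-\delta C)+a\delta S^2\le0.\tag{16}$$

Put $\ell=2a^2+a+1$ and $w=\kappa_0/\cos\theta=2a^2(c-a)/(1-a^2)$. By (14), $4\kappa_0-\delta C=2\ell\kappa_0S^2$, and
$$E(\kappa_0)=2S^2\cos^2\theta\,\big[\ell(w+1-2a)^2-(1-2a)(1-a)\big].$$
The bracket is positive if $a>1/2$. If $a\le1/2$, it increases with $c$, and at $c=3/5$ it equals
$$\frac{4a^2}{(1-a^2)^2}\big(0.005-0.19\varepsilon+2.58\varepsilon^2+0.6\varepsilon^3-0.48\varepsilon^4\big).$$
This is positive for $0\le\varepsilon\le1/6$, since the quadratic part has negative discriminant.

By compactness, $E(\kappa_0)\ge S^2/K$, uniformly as $c\to\bar c$. Also
$$E'(\kappa_0)=4(\kappa_0+aC)+O(S^2)\ge-KS^2,$$
since $C\ge0$ for $\theta\le30^\circ$ and $S$ is bounded below otherwise. As $E$ is convex in $\kappa$,
$$E(\kappa)\ge S^2\big(K^{-1}-K(\bar c-c)\big).$$
This contradicts (16) when $c$ is close to $\bar c$. ∎

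At a smooth crest, Lemma 4 gives $\kappa\le1/15$, that is, $k\le2/5$. This proves the acceleration bound.

Where $k=0$ we have $P_1=-\cos4\theta$. Hence
$$\theta_*<32^\circ,\qquad a<0.533,\qquad C>-0.105.$$

Lemma 4 can also be written as $\kappa\le\bar\kappa(a)$, where $\bar\kappa>0$ and
$$\bar\kappa(a)^2=\frac{a^3(0.6-a)^2}{(1-a)^2(1+a)}.$$
This function is log-concave, and it decreases for $a\ge1/2$. At $a=0.4$ its value is less than $0.00508$, and its logarithmic derivative is $5/42$. At $a=1/2$ its value is $1/300$. It follows that
$$\kappa\le0.072\ \text{ everywhere},\qquad \kappa\le0.058\ \text{ if }\theta\ge30^\circ.\tag{17}$$

### 3.3. A nonlinear barrier

Assume from now on, for a contradiction, that $\theta_*\ge30.7^\circ$. Let
$$Z(\Omega)=\frac\Omega{40}+\frac{\Omega}{8(1+\Omega)}.$$
Substituting $1+\Omega=\sqrt5e^{\chi}$ gives $20Z-2=\sqrt5\sinh\chi$. So on the strip $|\operatorname{Im}\zeta|<\sqrt5/20$ there is a holomorphic inverse $\Omega(\zeta)$, namely the unique solution of $Z(\Omega)=\zeta$ with $\operatorname{Re}\Omega>-1$. It is positive for $\zeta>0$, and has positive imaginary part when $\operatorname{Im}\zeta>0$.

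At a surface point with $\kappa\ge0$, define $\varrho\ge0$ by
$$\kappa=\frac{\varrho(1+5n)}{40},\qquad n=\frac1{1+2\varrho C+\varrho^2}.\tag{18}$$
The right side of the first equation is strictly increasing in $\varrho$. Indeed, its derivative is $(1-5(\varrho^2-1)n^2)/40$, while $1/n\ge0.895(1+\varrho^2)$ and $(\varrho^2-1)/(1+\varrho^2)^2\le1/8$. By (17), $\varrho<3$, so $n>1/16$ and $\varrho C>-1$.

Put
$$m=1-n,\qquad\sigma=\frac{n\varrho^2}8,\qquad J=\frac{1+5n^2}{1+5n},\qquad\delta=\sigma+2C\kappa .$$
Direct calculation gives
$$Z(\varrho e^{3i\theta})=\delta-\kappa e^{-3i\theta},\qquad\delta=\frac m8+\frac{\varrho C}{20}=\frac m8+\frac{m-8\sigma}{40n},\tag{19}$$
$$\sigma=\frac{200n\kappa^2}{(1+5n)^2}=\frac{50}9\kappa^2\,\frac{1-m}{(1-5m/6)^2}.\tag{20}$$
If $m\ge0$, then
$$\tfrac{50}9\kappa^2\le\sigma\le10\kappa^2,\qquad1-\tfrac56m\le J\le1.\tag{21}$$

Let $c$ be the maximum of $P_2:=a+\delta$ over the part of the closed surface of $Q$ where $\kappa\ge0$. This set is compact, because $\kappa\to-1/3$ at infinity. At a corner, $\kappa=0$ and $P_2=1/2$.

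At a steepest point, $\kappa=a|C|$. Since $\varrho=2|C|$ in (18) gives only $\kappa=0.3|C|$, we have $\varrho>2|C|$ there, and so $m>0$. By (21),
$$P_2\ge a+\Big(\frac{50}9-\frac2a\Big)(aC)^2$$
at that point. The right side increases with $\theta$ for $\theta\ge30^\circ$. At $30.7^\circ$ we have $a>0.510885$ and $a|C|>0.01872$. Therefore
$$c>a_*,\qquad c>0.51145.\tag{22}$$

Let $x_1$ be a point where $P_2=c$. It is regular. By (22), $\delta>0$ there, and hence $\kappa>0$ and $m>0$. Moreover $\theta>0$ there. Indeed, if $\theta=0$, then $\kappa\le1/15$ forces $\varrho<1.47$, and so $P_2<0.5114$.

On the open set $\mathcal O=\{z\in Q:\operatorname{Im}A<0\}$ consider
$$\mathcal U=\arg\Omega(c-A)-3\theta .$$
By (17) and the maximum principle, $0<\operatorname{Im}(c-A)\le0.072<\sqrt5/20$ in $\mathcal O$. So $\mathcal U$ is well defined, bounded and harmonic. We check that $\mathcal U\le0$ on $\partial\mathcal O$.

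- Where $A$ is real, Lemma 2 and (22) give $c-A>0$. Thus $\mathcal U=-3\theta\le0$.
- Every other boundary point is on the surface, with $\kappa S>0$. There $c-A=Z(\varrho e^{3i\theta})+(c-P_2)$, with $c-P_2\ge0$. By the uniqueness in (18), the only point of the line $\operatorname{Im}\zeta=\kappa S$ at which $\arg\Omega(\zeta)=3\theta$ is $Z(\varrho e^{3i\theta})$. Also $\arg\Omega(\zeta)\to0$ as $\operatorname{Re}\zeta\to+\infty$. Hence $\mathcal U\le0$.

So $\mathcal U\le0$ in $\mathcal O$, with equality at $x_1$.

We apply Lemma 3 at $x_1$, with $\Psi=\log\Omega$, $\gamma=3$ and $\omega=\Omega Z'(\Omega)$, where $\Omega=\varrho e^{3i\theta}$. Since $e^{3i\theta}\Omega/(1+\Omega)^2=\varrho n^2(e^{3i\theta}+\varrho)^2$, we find
$$e^{3i\theta}\omega=\kappa-2S^2J\kappa+2iS(CJ\kappa+n\sigma).$$
The imaginary part is clearly positive if $C\ge0$. If $C<0$, then (17), (19) and (21) give
$$m\le8\sigma\le80\kappa^2<0.27.\tag{23}$$
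So $n>1/2$, while $\delta>0$ gives $\sigma>2|C|\kappa$. The imaginary part is again positive.

Lemma 3 now shows that, at $x_1$,
$$\mathcal E:=E/S^2=-b(\kappa+aC)+6J\kappa(\kappa+2aC)+6an\sigma\le0.\tag{24}$$
On the other hand, (22) says that, at $x_1$,
$$\delta-\varepsilon>0.01145.\tag{25}$$
It remains to show that (17), (24) and (25) are incompatible. This is elementary algebra.

### 3.4. The case $\theta\le30^\circ$

Here $0\le\varepsilon\le1/6$, $\delta\ge m/8$ and $m\ge8\sigma\ge400\kappa^2/9$. Using (14) and the identity $2CJ\kappa+n\sigma=\delta-m^2/8$, we obtain
$$\mathcal G:=\frac{\mathcal E}{6a}=\delta-\frac{m^2}8-\Gamma-\frac b{6a}\kappa+\frac Ja\kappa^2,$$
where
$$\Gamma=\tfrac12\varepsilon-\tfrac43\varepsilon^2+\tfrac23\varepsilon^3\le\tfrac12\varepsilon-1.22\,\varepsilon^2 .$$
Minimizing the last two terms of $\mathcal G$ over $\kappa$ gives
$$\mathcal G\ge\delta-\frac{m^2}8-\Gamma-\frac DJ,\qquad D=\frac{a^4(1+a)}9\le\frac1{96}-0.09\,\varepsilon+0.31\,\varepsilon^2.\tag{26}$$
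We show that $\mathcal G>0$ in each of three ranges of $m$.

**(i) $m\le1/7$.** By (25), $\delta-\Gamma\ge0.0057+m/16$. Also $m/16-m^2/8\ge1.98\kappa^2$, $J/a\ge1.76$ and $b/(6a)\le0.2887$. Hence
$$\mathcal G\ge0.0057-0.2887\kappa+3.74\kappa^2>0,$$
because the discriminant is negative.

**(ii) $1/7\le m\le1/3$.** Here $1\le1/J\le1+1.2m$, so
$$\Gamma+D/J\le(1+1.2m)/96+0.41\varepsilon .$$
By (25) and (26),
$$\mathcal G\ge-0.0058+0.06125\,m-m^2/8 .$$
This concave function is positive at $m=1/7$ and at $m=1/3$.

**(iii) $m\ge1/3$, that is, $n\le2/3$.** The minimum of $J$ over $n>0$ is $2(\sqrt6-1)/5$, so $1/J\le1.73$. Therefore
$$\Gamma+D/J\le0.01803+0.3443\varepsilon-0.68\varepsilon^2\le0.0188+0.3\varepsilon .$$
By (25) and (26), $\mathcal G\ge0.7\delta-m^2/8-0.0154$.

By (17) and (20),
$$8\sigma\le\frac{8.3n}{(1+5n)^2}\le0.5-0.3n .$$
The last inequality holds because
$$(0.5-0.3n)(1+5n)^2-8.3n=7.5(n-0.3)^2(\tfrac23-n)+0.075n+0.05 .$$
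So (19) gives $\delta\ge m/8+(0.5-0.7n)/(40n)$, and
$$800\,n\,\mathcal G\ge7-52.12n+130n^2-100n^3>100\big(n-\tfrac{19}{60}\big)^2\big(\tfrac23-n\big)\ge0 .$$

In each range we have contradicted (24).

### 3.5. The case $30^\circ<\theta<32^\circ$

Put $\nu=-aC=(2a-1)\cos\theta>0$. Then
$$0.577\nu\le a-\tfrac12\le0.59\nu,\qquad\kappa\le0.058 .$$

For $0\le m\le0.27$ we have $(1-m)/(1-5m/6)^2\le1+0.8m$. By (20) and (23), $m\le\frac{400}9\kappa^2(1+0.8m)$. It follows that
$$m\le51\kappa^2<0.2,\qquad\sigma\le5.56\kappa^2+227\kappa^4,\tag{27}$$
and
$$n\sigma=\tfrac{50}9\kappa^2\Big(1-\frac m{6-5m}\Big)^2\ge\tfrac{50}9\kappa^2(1-0.4m)\ge5\kappa^2 .$$

The function $b=4a^{5/2}(1+a)^{1/2}$ is convex in $a$, and its chord over $[0.5,0.533]$ has slope less than $5$. With $b_0=\sqrt3/2$, this gives $0\le b-b_0\le3\nu$. The three terms of (24) therefore satisfy
$$\begin{aligned}
-b(\kappa-\nu)&\ge-b_0(\kappa-\nu)-\tfrac34\kappa^2,\\
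6J\kappa(\kappa-2\nu)&\ge(6-5m)\kappa^2-12\kappa\nu,\\
6an\sigma&\ge\tfrac{50}3\kappa^2(1-0.4m)+17\nu\kappa^2 .
\end{aligned}$$
Adding these and using (27),
$$\mathcal E\ge\nu(0.866-12\kappa+17\kappa^2)-0.8661\kappa+21.91\kappa^2-595\kappa^4.\tag{28}$$
The coefficient of $\nu$ is positive.

We next claim that
$$\nu(0.583-3.9\kappa)\ge0.01145-\sigma.\tag{29}$$
Inequality (25) reads
$$\sigma+\nu\Big(\frac1{2\cos\theta}-\frac{2\kappa}a\Big)>0.01145 .$$
If $\theta\le30.8^\circ$, then $1/(2\cos\theta)<0.583$ and $2/a>3.9$, so (29) follows. If $\theta\ge30.8^\circ$, then $\nu>0.0214$, and (29) follows from (21) and
$$0.0214(0.583-3.9\kappa)+5.5\kappa^2>0.012 .$$

Multiply (28) by $0.583-3.9\kappa>0$, and insert (29) and (27). With $t=10\kappa\in[0,0.58]$, this gives
$$\begin{aligned}(0.583-0.39t)\,\mathcal E\ \ge\ &(0.01145-0.0556t^2-0.0227t^4)(0.866-1.2t+0.17t^2)\\&+(0.583-0.39t)(-0.08661t+0.2191t^2-0.0595t^4).\end{aligned}$$
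On expanding, the right side is at least $10^{-3}\Pi(t)$, where
$$\Pi(t)=9.915-64.24t+115.3t^2-18.73t^3-63.8t^4+48t^5 .$$
On $[0,0.58]$ the function $\Pi''$ is decreasing, and $\Pi''(0.58)>90$. Also $\Pi(0.33)>0.03$ and $|\Pi'(0.33)|<0.6$. Hence $\Pi>0.03-0.6^2/180>0$ on this interval.

Thus $\mathcal E>0$, which again contradicts (24). The assumption $\theta_*\ge30.7^\circ$ is therefore false, and Theorem B is proved. ∎
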